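\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\stm}[1]{\subsection*{#1}}

\begin{document}

\title[Transcendental quadrature domains]{Transcendental quadrature domains and the Schwarz potential conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Planar quadrature domains are bounded by algebraic curves and are extremal solutions of a truncated $L$-problem of moments. We prove that in every dimension $n\geq 3$, and for every type of quadrature formula except the mean value formula, almost every starlike quadrature domain has a nowhere algebraic boundary. This answers a question of H.~S.~Shapiro in all dimensions and proves a conjecture of Lundberg, previously known only for $n=4$. We also show that almost every such domain is a counterexample to the Schwarz potential conjecture of Khavinson and Shapiro. Both results come from an exact expansion of the moment equations near the ball.
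\end{abstract}

\maketitle

\section{Introduction}

In [P], Putinar studied the shapes which are determined, among all densities $0\leq\phi\leq 1$ on a given compact set, by finitely many of their moments. By the convexity theory of M.~G.~Krein these are, in any dimension, the sets defined by one polynomial inequality. In the plane much more can be said, for two reasons. First, quadrature domains are among these extremal shapes, and they form the class in which the reconstruction from moments is explicit. Second, the generating function of all the moments of a domain, its exponential kernel, continues analytically wherever the Schwarz function of the boundary does ([P], Theorem 3.7). Each of these facts has a counterpart in $\R^n$ which is an old problem of potential theory. The present paper settles both problems, in the negative, for every $n\geq3$.

Let us state them precisely. A bounded domain $\Omega\subset\R^n$ is a {\it quadrature domain} of type $d=(d_1,\ldots,d_N)$ if there are nodes $a_j\in\Omega$ and real coefficients $c_{j\alpha}$ such that
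\begin{equation}\label{qf}
\int_\Omega h\,dx=\sum_{j=1}^N\sum_{|\alpha|\leq d_j}c_{j\alpha}\,\partial^\alpha h(a_j)
\end{equation}
for all integrable harmonic functions $h$. The type $N=1$, $d_1=0$ corresponds to balls and will be called {\it trivial}. A boundary is {\it algebraic} if a non-zero polynomial vanishes on it. For $n=2$ the boundary of a quadrature domain is always algebraic, by Aharonov and Shapiro [AS]; see also [G1]. Shapiro asked whether this holds for $n\geq3$ ([Sh], p.~40), and Lundberg [L] conjectured that it fails in every such dimension. Eremenko and Lundberg [EL] found a counterexample for $n=4$. They relied on a reduction of axially symmetric potentials to one complex variable which is special to $\R^4$, and which Karp [K] had used to construct algebraic examples; see also [KL]. The other dimensions, and in particular $n=3$, remained open.

Our first result (Theorem 4.5) shows that algebraic boundaries are the exception:\medskip

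{\it For every $n\geq3$ and every non-trivial type, the starlike quadrature domains with algebraic boundary form a countable union of proper analytic subsets of the connected space of parameters.}\medskip

The same holds along each family of domains with two nodes and fixed positive weights. For instance, the connected homogeneous body in $\R^3$ which attracts like two equal point masses has a transcendental boundary for all but countably many distances between the points. Such domains are not determined by any finite set of their moments (Corollary 4.6).

For the second problem, let $\Gamma$ be a non-singular real analytic hypersurface and $f$ an entire function. The {\it Cauchy problem with data $f$} asks for the harmonic function $W$ near $\Gamma$ such that $W-f$ vanishes on $\Gamma$ together with its gradient. The solution for $f=|x|^2/2$ is the {\it Schwarz potential} of $\Gamma$; in the plane its complex gradient is the Schwarz function. Khavinson and Shapiro conjectured that the solution with any entire data extends harmonically to every domain to which the Schwarz potential extends; see [KS], [KhL] and [L], \S2.3. When $\Gamma=\partial\Omega$, the solutions with polynomial data describe the continuation of the potentials of polynomial densities on $\Omega$, which generate all the moments of $\Omega$. The conjecture is true in the plane and for spheres, and a generic version is due to Sternin and Shatalov; see [KhL], [L]. Our second result (Theorem 5.1) is:\medskip

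{\it For every $n\geq3$ and almost every starlike quadrature domain of each non-trivial type, the solution with data $|x|^4$ does not extend to the complement of the nodes in $\Omega$, although the Schwarz potential does.}\medskip

Among the examples for both results there are strictly convex domains arbitrarily close to a ball. In $\R^4$ we also give a counterexample to the Schwarz potential conjecture on an algebraic hypersurface.

No quadrature domain in $\R^3$ other than the ball is known explicitly, so the proofs are indirect. We let the quadrature formula collapse to the mean value formula, and rescale the complexified boundary at the same rate. After a Lagrange inversion, the infinitely many moment equations become a single equation which can be solved term by term. If the boundaries were algebraic, every term would be an algebraic function. The first term is algebraic, but in $\R^3$ the second one is already, in the simplest case, an elliptic integral.

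Section 2 constructs the space of parameters, by standard methods. Section 3 derives the expansion just mentioned. Section 4 treats algebraic boundaries and the $L$-problem. Section 5, which does not depend on Section 4, treats the Schwarz potential.

\section{Families of quadrature domains}

Throughout the paper $n\geq3$, $S$ is the unit sphere and $\omega$ is the volume of the unit ball. The Newtonian potential $U^\mu=\Phi_n*\mu$ is normalized by $-\Delta U^\mu=\mu$, and $U^\Omega$ is the potential of $\chi_\Omega$. By a {\it starlike domain} we mean a set
$$\Omega_R=\{r\theta;\ \theta\in S,\ 0\leq r<R(\theta)\},$$
where $R$ is positive and real analytic on $S$. For quadrature domains analyticity follows from $R\in C^2$, by the theorem of Kinderlehrer and Nirenberg [KN]. A starlike domain containing the support of a distribution $\mu$ satisfies $\int_\Omega h\,dx=\mu(h)$ for all integrable harmonic $h$ if and only if $U^\Omega=U^\mu$ outside $\Omega$. We will use Novikov's theorem [N]: {\it two starlike domains with the same potential near infinity coincide.}

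The local solvability of the inverse potential problem goes back to Sretenskii and Ivanov, see [I]. We need analytic dependence on the data, so we include a proof. Fix $0<\gamma<1$. For a compact set $K$, let $\HH(K)$ be the Banach space of bounded harmonic functions on $\R^n\setminus K$ which vanish at infinity.

\stm{Proposition 2.1} {\it Let $\Omega=\Omega_{R_0}$ be starlike, let $K\subset\Omega$ be compact, and suppose that $U_0\in\HH(K)$ equals $U^\Omega$ outside $\Omega$. Then every $U\in\HH(K)$ close to $U_0$ is the exterior potential of a starlike domain $\Omega_{R(U)}\supset K$, and the map $U\mapsto R(U)\in C^{2,\gamma}(S)$ is real analytic.}\bigskip

{\it Proof.} Put $\Lambda=2-x\cdot\nabla$. This operator preserves harmonic functions. Differentiating $U^{\lambda\Omega_R}(x)=\lambda^2U^{\Omega_R}(x/\lambda)$ at $\lambda=1$ we get
$$\Lambda U^{\Omega_R}(x)=\int_S\Phi_n(x-R(\eta)\eta)\,R(\eta)^n\,d\eta .$$
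For $(R,U)$ near $(R_0,U_0)$ in $C^{2,\gamma}(S)\times\HH(K)$ define
$$\Psi(R,U)(\theta)=[\Lambda(U^{\Omega_R}-U)](R(\theta)\theta).$$
The map $\Psi$ is real analytic with values in $C^{2,\gamma}(S)$. For the first term this follows from the theorem of Lanza de Cristoforis and Rossi [LR]: the trace of a simple layer potential, pulled back to $S$, is a $C^{2,\gamma}$-valued analytic function of the $C^{2,\gamma}$ embedding of $S$ and of the $C^{1,\gamma}$ density. For the second term it holds because the elements of $\HH(K)$ extend holomorphically, with uniform bounds, to a fixed complex neighbourhood of $\partial\Omega$.

Suppose that $\Psi(R,U)=0$ and put $u=U-U^{\Omega_R}$. By the maximum principle $\Lambda u=0$ outside $\Omega_R$. So $u$ is proportional to $|x|^2$ on each exterior ray, and since it tends to zero it vanishes. On the inner side of the boundary $\Delta u=1$, and the components of $\nabla u$ are harmonic with zero boundary values. Hence $u$ is $C^2$ up to the boundary, and $R$ is analytic by [KN].

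It remains to see that $A=\partial_R\Psi(R_0,U_0)$ is invertible. For $\rho\in C^{2,\gamma}(S)$ let
$$V_\rho(x)=\int_S\Phi_n(x-R_0(\eta)\eta)\,R_0(\eta)^{n-1}\rho(\eta)\,d\eta,\qquad (x\notin\Omega).$$
Let $\rho>0$ and $t\downarrow0$. The functions $t^{-1}\Lambda(U^{\Omega_{R_0+t\rho}}-U_0)$ are harmonic outside $\Omega_{R_0+t\rho}$, with boundary values $A\rho+o(1)$. By the maximum principle they converge outside $\overline\Omega$ to the solution of the exterior Dirichlet problem with data $A\rho$. They also converge to $\Lambda V_\rho$. Thus $A\rho$ is the exterior boundary value of $\Lambda V_\rho$, and by linearity this is so for all $\rho$.

Since $n\geq3$, the map $\rho\mapsto V_\rho$ is an isomorphism onto the space of exterior harmonic functions which are $C^{3,\gamma}$ up to the boundary and vanish at infinity. The Kelvin transform takes $\Lambda$ into the boundary operator $n+x\cdot\nabla$ on the bounded domain $\Omega_{1/R_0}$. This regular oblique derivative problem is uniquely solvable ([GT], Theorem 6.31, and Schauder regularity). So $A$ is invertible, and the analytic implicit function theorem completes the proof.\bigskip

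The next lemma is a form of the known principle that Hele-Shaw growth preserves starlikeness; compare [DF].

\stm{Lemma 2.2} {\it For two starlike domains $D_1,D_2$ there is a starlike domain $\Omega\supset\overline{D_1}\cup\overline{D_2}$ such that $U^\Omega=U^{D_1}+U^{D_2}$ outside $\Omega$.}\bigskip

{\it Proof.} Let $f=\chi_{D_1}+\chi_{D_2}$ and let $u$ be the smallest non-negative function with $\Delta u\leq1-f$. By the theory of the obstacle problem (see [G2]), $u$ is $C^1$, has compact support, increases with $f$, and satisfies $\Delta u=(1-f)\chi_\Omega$, where $\Omega=\{u>0\}$. The function $u$ is superharmonic in $D_j$, and $\Delta u\leq-1$ near the origin. Hence $u>0$ in $D_j$. Since $\nabla u=0$ wherever $u=0$, Hopf's lemma gives $\overline{D_j}\subset\Omega$. Therefore $u=U^f-U^\Omega$.

Let $L$ be a Lipschitz constant for the logarithms of the radial functions of $D_1$ and $D_2$. If a rotation $g$ moves the points of $S$ by angles at most $s$, and $\lambda\geq e^{Ls}$, then $gD_j\subset\lambda D_j$. The construction of $\Omega$ is monotone and commutes with rotations and dilations, so $g\Omega\subset\lambda\Omega$. Consequently $\Omega=\Omega_R$, where $\log R$ is $L$-Lipschitz. Near $\partial\Omega$ we have $u\geq0$ and $\Delta u=\chi_{\{u>0\}}$, and the set $\{u=0\}$ has positive density at each boundary point. By Caffarelli's regularity theorem [C] and [KN], $\partial\Omega$ is an analytic hypersurface. The Lipschitz bound makes it transversal to the rays, so $R$ is analytic.\bigskip

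We call $\Omega$ the {\it sum} of $D_1$ and $D_2$.

Fix a type $d$ and put the first node at the origin. Let $p=(a_2,\ldots,a_N;c_{j\alpha})$ be the vector of the remaining parameters, and let $\mu_p(h)$ be the right side of (\ref{qf}). We allow nodes to coincide and coefficients to vanish. Denote by $\Q_d$ the set of those $p$ for which a starlike domain $\Omega(p)$, containing the nodes, satisfies (\ref{qf}). This domain is unique. Every smooth convex quadrature domain of type $d$ is a translate of some $\Omega(p)$. A family of starlike domains will be called {\it analytic} if its radial function depends real analytically on the parameters, as an element of $C^{2,\gamma}(S)$.

\stm{Theorem 2.3} {\it The set $\Q_d$ is non-empty, open and connected, and the family $\Omega(p)$, $p\in\Q_d$, is analytic.}\bigskip

{\it Proof.} The map $p\mapsto U^{\mu_p}\in\HH(K)$ is analytic as long as the nodes are interior to $K$. So openness and analyticity follow from Proposition 2.1 and Novikov's theorem.

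Write $p+t$ for the parameter of $\mu_p+t\delta_0$. If $p\in\Q_d$, then $p+t\in\Q_d$ for all $t>0$: take the sum of $\Omega(p)$ and the centered ball of volume $t$. Next let $p$ run over an arbitrary compact set. After a dilation by $(\omega/t)^{1/n}$, the potential of $\mu_p+t\delta_0$ tends uniformly to that of $\omega\delta_0$ in $\HH(\{|x|\leq1/2\})$, as $t\to\infty$. By Proposition 2.1 for the unit ball, $p+t\in\Q_d$ for all these $p$ and all large $t$. Hence any two points $p,q\in\Q_d$ are joined in $\Q_d$ by the polygonal line $p,\ p+t,\ q+t,\ q$.\bigskip

Two one-parameter families will be used to test the whole space. Let $e$ be the first coordinate vector, and let $\mu$ be a real distribution on $\R$ with finite support and $\mu(1)=1$. For small real $\e$, Proposition 2.1 gives an analytic family $\Omega_\e$, starting at the unit ball, such that
\begin{equation}\label{ax}
\int_{\Omega_\e}h\,dx=\omega\,\mu\big(v\mapsto h(\e v e)\big).
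\end{equation}
These domains are strictly convex, and by uniqueness they are symmetric about the axis $\R e$. We speak of the {\it dipole family} when
$$\mu(f)=f(0)+f'(0)/n,$$
and of a {\it two-point family} when
$$\mu(f)=c_1f(b_1)+c_2f(b_2),\qquad (b_1\neq b_2,\ \ c_1,c_2>0,\ \ c_1+c_2=1).$$
If some $d_j\geq1$, then $\Q_d$ contains the dipole family. If $N\geq2$, it contains the two-point families with $b_1=0$. In both cases the unused nodes are placed at the origin, with zero coefficients.

Finally, consider two overlapping balls of radii $r_1,r_2$, scaled so that $r_1^n+r_2^n=1$. We can place their centers at $\e r_1e$ and $-\e r_2e$, with $|\e|<1$. Both balls then contain the origin, so their sum is defined. By Proposition 2.1 and Novikov's theorem these sums form an analytic family on the whole interval $(-1,1)$. Near $\e=0$ it is the two-point family with $c_j=r_j^n$, $b_1=r_1$, $b_2=-r_2$. For $r_1=r_2$ its members are the {\it Neumann ovaloids} of [KL].

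\section{Expansion of the moment equations}

We now solve (\ref{ax}) in power series. Put
$$\nu=\frac n2,\qquad\kappa=\frac2n,\qquad m(y)=\mu\big(v\mapsto(1-2vy)^{-\nu}\big)=\sum_{k\geq0}\frac{2^k(\nu)_k}{k!}\,\mu(v^k)\,y^k,$$
where $(\nu)_k=\nu(\nu+1)\cdots(\nu+k-1)$. For the dipole family $m(y)=1+y$. The coefficient of $y^k$ in a series $f$ is denoted by $[y^k]f$.

Let $t=\theta_1$, let $\sigma$ be the normalized measure on $S$, and let $Z_k(t)$ be the zonal spherical harmonic of degree $k$ with $Z_k(1)=1$. The harmonic polynomial $H_k(x)=|x|^kZ_k(x_1/|x|)$ equals $x_1^k$ on the axis. By the Rodrigues formula,
\begin{equation}\label{rod}
\int_S t^{k+2l}Z_k\,d\sigma=\frac{(k+2l)!}{2^{k+2l}\,l!\,(\nu)_{k+l}},\qquad(l\geq0),
\end{equation}
and all other powers of $t$ are orthogonal to $Z_k$. With $h=H_k$, formula (\ref{ax}) gives the following equations for the radial function $R$ of $\Omega_\e$:
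\begin{equation}\label{mom}
\frac n{k+n}\int_SR^{k+n}Z_k\,d\sigma=\e^k\mu(v^k),\qquad(k\geq0).
\end{equation}

Write $R=1+\sum_{j\geq1}\e^j\rho_j(t)$. Then $\rho_j$ is a polynomial of degree at most $j$, with the parity of $j$. Indeed, suppose this is known for smaller indices. The coefficient of $\e^j$ in $R^{k+n}$ is then $(k+n)\rho_j$ plus a polynomial of the stated kind. So (\ref{mom}) shows that $\rho_j$ is orthogonal to $Z_k$ whenever $k>j$ or $k-j$ is odd, as claimed.

Consequently there is a formal series $F\in\C[[\tau,s]]$, with $F(0,0)=1$, such that
$$R=F(\tau,s),\qquad\tau=\e t,\qquad s=\e^2/4 .$$
Inserting (\ref{rod}) into (\ref{mom}) we obtain
\begin{equation}\label{momF}
\sum_{l\geq0}\frac{s^l}{l!}\,\frac{(k+2l)!}{k!\,(\nu+k)_l}\,\frac n{k+n}\,[\tau^{k+2l}]F^{k+n}=[y^k]m .
\end{equation}
The exponent of $F$ depends on $k$, and we remove this dependence by a change of variable. Let $y=\tau/F(\tau,s)$, and let $G(y,s)$ be the series $F$ written in the variables $y,s$. Thus $\tau=yG$. The invariance of formal residues gives, for $M\neq j$,
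\begin{equation}\label{lag}
[\tau^j]F^M={\rm Res}\ \frac{G^{M-j}}{y^{j}}\Big(\frac{dy}y+\frac{dG}G\Big)=\frac M{M-j}\,[y^j]G^{M-j}.
\end{equation}
For $M=j>0$ the formula holds with $G^0/0$ read as $\log G$. In (\ref{momF}) we have $M-j=n-2l$, which is independent of $k$.

For $c>0$ let $I_c$ be the operator
$$I_cf(y)=y^{-c}\int_0^yv^{c-1}f(v)\,dv,\qquad I_cy^k=\frac{y^k}{k+c}.$$
Multiplying (\ref{momF}) by $y^k$ and summing over $k$, we arrive at the following result.

\stm{Theorem 3.1} {\it The series $G$ satisfies, in $\C[[y,s]]$,
\begin{equation}\label{master}
G^n+n\sum_{l\geq1}\frac{s^l}{l!}\,I_\nu I_{\nu+1}\cdots I_{\nu+l-1}\,\frac{\partial^{2l}}{\partial y^{2l}}\,\frac{G^{n-2l}}{n-2l}=m(y).
\end{equation}
In particular $G^n=m+sg_1+s^2g_2+\cdots$, where
\begin{align}
g_1&=-I_\nu(m^{-\kappa}m')',\label{g1}\\
g_2&=-I_\nu(m^{-\kappa}g_1)''-\tfrac12\,I_\nu I_{\nu+1}(m^{-2\kappa}m')'''.\label{g2}
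\end{align}}

As an illustration take $\mu=\delta_1$, so that $m=(1-2y)^{-\nu}$. The formulas give $g_1=-4\nu m$ and $g_2=8\nu(\nu-1)m$. This agrees with the equation $G^2(1-2y)=1-4s$ of the translated unit sphere.

The same computation gives the leading terms of some non-harmonic moments. Put $z=x_1+ix_2$.

\stm{Corollary 3.2} {\it For each $k\geq0$ one has $\int_{\Omega_\e}|x|^2z^k\,dx=\omega\e^k(\lambda_k+O(\e^2))$, where
\begin{equation}\label{wm}
\sum_{k\geq0}\frac{2^k(\nu)_k}{k!}\,\lambda_k\,y^k=\frac n{n+2}\,m(y)^{1+\kappa}.
\end{equation}}

{\it Proof.} The average of $z^k$ over the rotations about the axis is $H_k$. Hence the integral equals $\frac{n\omega}{k+n+2}\int_SR^{k+n+2}Z_k\,d\sigma$. Now apply (\ref{rod}), formula (\ref{lag}) with $M=k+n+2$ and $j=k$, and the identity $G(y,0)^n=m(y)$.

\section{Quadrature domains with algebraic boundary}

The boundary of a starlike domain is a connected analytic hypersurface. If it is not algebraic, then no open piece of it lies in an algebraic hypersurface.

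\stm{Lemma 4.1} {\it In an analytic family over a connected open set, either all boundaries are algebraic, of bounded degree, or the parameters of the algebraic boundaries form a countable union of proper analytic subsets.}\bigskip

{\it Proof.} The surface $\partial\Omega_R$ lies in a hypersurface of degree at most $D$ if and only if the Gram determinant in $L^2(S)$ of the functions $(R(\theta)\theta)^\alpha$, $|\alpha|\leq D$, is zero. Each of these determinants is an analytic function of the parameter.\bigskip

\stm{Lemma 4.2} {\it If the boundaries of the domains $\Omega_\e$ in {\rm(\ref{ax})} are algebraic of bounded degree, then all the series $g_j(y)$ are algebraic over $\C(y)$.}\bigskip

{\it Proof.} Let $P\neq0$ be a polynomial which vanishes on $\partial\Omega_\e$. Restrict it to a two-dimensional plane through the axis on which it is not identically zero, and let $(x_1,\rho)$ be coordinates in this plane. The product $P(x_1,\rho)P(x_1,-\rho)$ is a non-zero polynomial in $x_1=tR$ and $\rho^2=(1-t^2)R^2$. So for some fixed $D$ the functions $t^iR^j$, $0\leq i,j\leq D$, are linearly dependent for each $\e$.

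Their Gram matrix is analytic in $\e$ and singular. By Cramer's rule it has a real analytic null vector $(q_{ij}(\e))$ near $\e=0$ which is not identically zero. Then $\sum q_{ij}(\e)t^iR^j=0$. The substitution $\tau=\e t$ embeds $\C[[\tau,\e]]$ into $\C[t][[\e]]$. After multiplying by $\e^D$ and putting $\tau=yG$, we therefore get the non-trivial relation
$$\sum_{i,j}\e^{D-i}q_{ij}(\e)\,y^iG^{i+j}=0\qquad\mbox{in }\C[[y,\e]].$$

Let ${\bf k}$ be the algebraic closure of $\C(y)$ in $\C((y))$. We have shown that $G$, and hence also $X=G^n=\sum\e^jX_j(y)$, is algebraic over ${\bf k}((\e))$. Suppose that $X_i\in{\bf k}$ for all $i<j$. Then $\e^{-j}(X-\sum_{i<j}\e^iX_i)$ is a root of a non-zero polynomial over ${\bf k}[[\e]]$. Divide this polynomial by the highest power of $\e$ common to its coefficients, and set $\e=0$. It follows that $X_j$ is algebraic over ${\bf k}$, that is, $X_j\in{\bf k}$. By induction all $X_j$ belong to ${\bf k}$.\bigskip

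We also need an elementary criterion in the style of Liouville and Chebyshev.

\stm{Lemma 4.3} {\it a) Let $w$ be a non-zero algebraic function of $\xi$ with a power in $\C(\xi)$, and let $q\geq1$ be minimal with $w^q\in\C(\xi)$. If $\sum_{j<q}f_jw^j$, with $f_j\in\C(\xi)$, has an algebraic primitive, then each $f_jw^j$ has a primitive in $\C(\xi)w^j$.

b) Let $f=P(\xi)\prod_{i=1}^r(\xi-\xi_i)^{e_i}$, where the points $\xi_i$ are distinct, the exponents are rational, $e_i\notin\{0,1,2,\ldots\}$, and $P\neq0$ is a polynomial. If $\deg P\leq r-2$ and $\sum(e_i+1)>0$, then $f$ has no algebraic primitive.}\bigskip

{\it Proof.} a) The normalized trace of an algebraic primitive is a primitive in the field $\C(\xi,w)=\bigoplus_{j<q}\C(\xi)w^j$. Each summand is stable under differentiation.

b) Take $w=\prod(\xi-\xi_i)^{e_i+1}$. If $f$ has an algebraic primitive, then $f=(Hw)'$ with $H$ rational, by a). A finite pole of $H$ outside the points $\xi_i$ would be a pole of $f$. If $H$ had a pole of order $k\geq1$ at $\xi_i$, then $Hw$ would have the order $e_i+1-k\neq0$ there, and $f$ would have the order $e_i-k<e_i$. So $H$ is a non-zero polynomial, and $Hw$ grows at infinity with an exponent at least $\sum(e_i+1)>0$. Hence $f$ has at infinity an exponent at least $\sum e_i+r-1$. This contradicts $\deg P\leq r-2$.\bigskip

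\stm{Proposition 4.4} {\it In the dipole family, and in every two-point family, at most countably many boundaries are algebraic.}\bigskip

{\it Proof.} For $n\neq4$ it suffices, by Lemmas 4.1 and 4.2, to show that $g_1$ or $g_2$ is transcendental.\medskip

{\it The dipole, $n$ odd.} By (\ref{g1}), $y^\nu g_1$ is a primitive of
$$\kappa\,y^{\nu-1}(1+y)^{-1-\kappa}.$$
Neither exponent is an integer and $\nu-\kappa>0$, so Lemma 4.3 b) applies. For $n=3$ this primitive is an elliptic integral.\medskip

{\it The dipole, $n\geq6$ even.} Now $\nu\geq3$ is an integer. Put $w=(1+y)^{-\kappa}$, for which $q=\nu$. Expanding $y^{\nu-1}$ in powers of $1+y$ and integrating, we find
$$y^\nu g_1=P(y)w-P(0),$$
with a polynomial $P$ of degree $\nu-1$. The left side is $O(y^\nu)$, and $P$ cannot vanish to the order $\nu$. Hence $P(0)\neq0$. Since $2\kappa$ is not an integer, the same method shows that $I_{\nu+1}(w^2)'''\in\C(y)+\C(y)w^2$. By (\ref{g2}), the function $(y^\nu g_2)'$ belongs to $\C(y,w)$, and its component in $\C(y)w$ is
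$$P(0)\,y^{\nu-1}(y^{-\nu}w)''.$$
The residue of this component at $y=0$ is $P(0)(\nu-1)(\nu-2)\kappa(\kappa+1)/2\neq0$. By Lemma 4.3 a), $g_2$ is transcendental.\medskip

{\it Two points, $n\neq4$.} Suppose that $g_1$ is algebraic. Then $y^{\nu-1}(m^{1-\kappa})''$ has an algebraic primitive. Since $(\nu-1)(\nu-2)\neq0$, two integrations by parts show that $y^{\nu-3}m^{1-\kappa}$ has one too. Put $\ell_j=1-2b_jy$ and $\xi^2=\ell_1/\ell_2$. Then
\begin{equation}\label{sub}
m=\ell_2^{-\nu}\,\xi^{-n}(c_1+c_2\xi^n),\qquad \frac y{\ell_2}=\frac{1-\xi^2}{2(b_1-b_2)},\qquad d\Big(\frac y{\ell_2}\Big)=\frac{dy}{\ell_2^2}.
\end{equation}
Therefore $y^{\nu-3}m^{1-\kappa}dy$ is a non-zero constant multiple of
$$(1-\xi^2)^{\nu-3}\,\xi^{3-n}\,(c_1+c_2\xi^n)^{1-\kappa}\,d\xi .$$
We check that Lemma 4.3 b) applies to this expression.

For even $n\geq6$ take $P=(1-\xi^2)^{\nu-3}$, and let the points $\xi_i$ be $0$ and the $n$ roots of $c_1+c_2\xi^n$. Then $\deg P=n-6$, $r=n+1$ and $\sum(e_i+1)=n+2$.

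For odd $n$ take $P$ constant, and let the points $\xi_i$ be these $n$ roots, $\pm1$, and also $0$ if $n>3$. When $c_1\neq c_2$, the sum $\sum(e_i+1)$ equals $3$ for $n=3$ and $2n-2$ for $n>3$. When $c_1=c_2$, one root coincides with $-1$. The exponent there is $\nu-2-\kappa$, which is not an integer, and the sum decreases by one. In all cases we have a contradiction.\medskip

{\it The case $n=4$.} Here the result for the dipole is due to Eremenko and Lundberg [EL], and the domain with two equal weights was computed in [KL]. We give a short argument for all our families, based on the same reduction of Karp [K].

Let $U$ be the potential of the right side of (\ref{ax}), and let $u=U-U^{\Omega_\e}$. Let $D$ be the section of $\Omega_\e$ by the plane of the variable $z=x_1+ix_2$. Outside the nodes, the planar Laplacian of $x_2u$ in $D$ equals $x_2$. Hence
$$g(z)=(z-\overline z)^2+16i\,\frac{\partial(x_2u)}{\partial z}$$
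is holomorphic there. On $\partial D$ we have $g=({\mathcal S}(z)-z)^2$, where ${\mathcal S}$ is the Schwarz function of $\partial D$. On the real axis $g=8u$. The restriction of $U$ to this axis is a rational function $r$, and $U^{\Omega_\e}$ is analytic in $\Omega_\e$. So $g-8r$ is holomorphic in all of $D$.

For the dipole with $\e\neq0$, $g$ has a triple pole. For two points, $g-8r$ is bounded on $\partial D$, hence in $D$, uniformly for small $\e$. Thus $\e^2g(\e z)$ tends to a non-zero multiple of $c_1(z-b_1)^{-2}+c_2(z-b_2)^{-2}$. This function has simple zeros, so $g$ has a simple zero for small $\e\neq0$. In both cases the continuation of ${\mathcal S}=z\pm\sqrt g$ along a suitable loop in $D$ is $2z-{\mathcal S}$.

Suppose that $\partial\Omega_\e$ is algebraic. Then so is $\partial D$, and the graph of ${\mathcal S}$ lies in an irreducible algebraic curve in $\C^2$. By the above, this curve is invariant under $(z,w)\mapsto(z,2z-w)$. By the symmetry of $D$ it is invariant under $(z,w)\mapsto(w,z)$. The composition of the two maps is the shear
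$$(z,w)\mapsto(z,w)+(w-z)(1,1).$$
So the curve contains infinitely many points of a line $w-z={\rm const}$, and coincides with it. This is absurd, since $\partial D$ is a closed curve. An application of Lemma 4.1 finishes the proof.\bigskip

For a non-trivial type, $\Q_d$ contains one of the families of Proposition 4.4. Combining this with Theorem 2.3, Lemma 4.1 and the last paragraph of Section 2, we obtain our first main result.

\stm{Theorem 4.5} {\it Let $n\geq3$.

a) For every non-trivial type $d$, the set of $p\in\Q_d$ for which $\partial\Omega(p)$ is algebraic is a countable union of proper analytic subsets. In particular it has measure zero and is of the first category.

b) Fix $r_1,r_2>0$. The sum of two balls of radii $r_1,r_2$, with centers at distance $\ell<r_1+r_2$, has an algebraic boundary for at most countably many $\ell$.}\bigskip

We return to the $L$-problem of moments.

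\stm{Corollary 4.6} {\it Let $\Omega$ be a domain of Theorem 4.5 outside the exceptional set, and let $K$ be a closed ball containing $\overline\Omega$ in its interior. For every $k$ there are $\eta>0$ and a function $\phi$ on $K$, with $\eta\leq\phi\leq1-\eta$, which has the same moments as $\chi_\Omega$ up to the degree $k$. Thus $\chi_\Omega$ is not an extremal solution of any truncated $L$-problem on $K$.}\bigskip

{\it Proof.} Let $\Sigma$ be the convex set of moment vectors, up to the degree $k$, of the functions $0\leq\phi\leq1$ on $K$. Suppose that the vector of $\chi_\Omega$ lies on the boundary of $\Sigma$. Then $\chi_\Omega$ maximizes $\int_KP\phi\,dx$ for some polynomial $P\neq0$ (cf. [P], Section 2). This forces $P\geq0$ in $\Omega$ and $P\leq0$ in $K\setminus\Omega$, so $P=0$ on $\partial\Omega$, which is excluded. Hence the vector is interior to $\Sigma$. It is therefore a convex combination, with positive weights, of the moment vector of the constant $1/2$ and another point of $\Sigma$.

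\section{Analytic continuation and the Schwarz potential}

Let $\Omega$ be a starlike quadrature domain with distribution $\mu$, and let $A$ be its set of nodes. The Schwarz potential of $\partial\Omega$ is, on the inner side of the boundary,
$$\tfrac12|x|^2-n(U^\mu-U^\Omega).$$
It is harmonic in $\Omega\setminus A$. This set is simply connected, so harmonic continuation along all paths in it is the same as single-valued extension.

\stm{Theorem 5.1} {\it Let $n\geq3$ and let $d$ be a non-trivial type. For almost every $p\in\Q_d$, the solution of the Cauchy problem on $\partial\Omega(p)$ with data $|x|^4$ has no harmonic extension to $\Omega(p)\setminus A$. The same holds for the sum of two overlapping balls of given radii, for almost every distance between the centers. In particular, the Schwarz potential conjecture is false in every dimension $n\geq3$.}\bigskip

{\it Proof.} Let $z_1,z_2,\ldots$ be the values of $z=x_1+ix_2$ at the $N$ nodes, repeated periodically. Define
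$$E_k(z)=\prod_{i=1}^k(z-z_i),\qquad M_k(p)=\int_{\Omega(p)}|x|^2E_k(z)\,dx .$$
The polynomials $E_k(z)$ are harmonic in $\R^n$.

Suppose that the solution $W$ extends to $\Omega\setminus A$, and put $v=|x|^4-W$. Then $\Delta v=4(n+2)|x|^2$, and $v$ has zero Cauchy data on $\partial\Omega$. Let $\psi$ be a smooth function which is $0$ near $A$ and $1$ outside the $\eta$-neighbourhood $A_\eta$ of $A$. By Green's formula $\int_\Omega\Delta(\psi v)E_k\,dx=0$. The bounded function $4(n+2)|x|^2-\Delta(\psi v)$ vanishes in $\Omega\setminus A_\eta$. Hence
$$|M_k|\leq C_\eta\sup_{A_\eta}|E_k|\leq C_\eta\,C^k\eta^{\lfloor k/N\rfloor},$$
with $C$ independent of $\eta$. Since $\eta$ is arbitrarily small,
\begin{equation}\label{dec}
\lim_{k\to\infty}|M_k(p)|^{1/k}=0 .
\end{equation}

Assume now that (\ref{dec}) holds on a set of positive measure, either in $\Q_d$ or in the interval which parametrizes the sums of two balls. The radial function and the numbers $z_i$ extend holomorphically to a connected complex neighbourhood ${\mathcal U}$ of the parameter set. Writing $M_k$ in polar coordinates, we see that it extends to ${\mathcal U}$ as well, and that $|M_k|\leq C^{k+1}$ locally uniformly. So the functions $\varphi_k=k^{-1}\log|M_k|$ are plurisubharmonic, or identically $-\infty$, and locally uniformly bounded above.

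We use a standard compactness theorem ([H], Theorem 4.1.9). Either $\varphi_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a plurisubharmonic function $\varphi\not\equiv-\infty$. In the second case the upper limit of the subsequence equals $\varphi$ outside a pluripolar set [BT], so (\ref{dec}) can hold only on a pluripolar set. The real points of a pluripolar set have Lebesgue measure zero. Therefore (\ref{dec}) holds locally uniformly on all of ${\mathcal U}$.

In particular it holds uniformly on a complex disk $|\e|\leq\e_0$, along the dipole family or a two-point family. There $z_i=\e\beta_i$, where the $\beta_i$ belong to the support of the distribution $\mu$ in (\ref{ax}). Put $e_k(z)=\prod_{i\leq k}(z-\beta_i)$. Let $\lambda$ be the linear functional on polynomials defined by $\lambda(z^k)=\lambda_k$, with $\lambda_k$ as in Corollary 3.2. Since $E_k(z)=\e^ke_k(z/\e)$, that corollary gives
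$$M_k=\omega\e^k(\lambda(e_k)+O(\e^2)).$$
By Cauchy's inequalities, $|\lambda(e_k)|^{1/k}\to0$. Hence the series
$$\Theta(z)=\sum_{k\geq0}\frac{\lambda(e_k)}{e_{k+1}(z)}$$
is holomorphic outside the support of $\mu$. For every polynomial $f$ we have $\lambda(f)=\frac1{2\pi i}\oint f\Theta\,dz$, as one checks on the basis $e_k$. The contour consists of arbitrarily small circles around the points of the support. Formula (\ref{wm}) now reads, for small $y$,
$$\frac n{n+2}\,m(y)^{1+\kappa}=\frac1{2\pi i}\oint(1-2zy)^{-\nu}\,\Theta(z)\,dz .$$
The right side continues analytically along every path in $\C$ on which all the functions $1-2\beta_iy$ are different from zero.

We claim that such a path leads to a simple zero of $m$. For the dipole this is the point $y=-1$. For two points we use (\ref{sub}), with
$$y=\frac{1-\xi^2}{2(b_1-b_2\xi^2)} .$$
On the connected set where $\xi\neq0$ and $b_2\xi^2\neq b_1$, the map $\xi\mapsto y$ is locally biholomorphic and $\ell_1\ell_2\neq0$. This set contains the starting point $\xi=1$. Since $n\geq3$, it also contains one of the $n$ simple roots of $c_1+c_2\xi^n$. The claim follows.

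As $0<\kappa<1$, the function $m^{1+\kappa}$ is ramified at a simple zero of $m$. This contradiction proves Theorem 5.1.\bigskip

For $n=2$ the exponent $1+\kappa$ is an integer, and the obstruction disappears. The next example shows that the failure of the conjecture is not caused by the transcendence of the boundary.

\stm{Proposition 5.2} {\it There is a starlike quadrature domain in $\R^4$, with two nodes and with algebraic boundary, for which the solution of the Cauchy problem with data $x_1^3$ is singular along the whole segment joining the nodes.}\bigskip

{\it Proof.} For real $(\alpha,\beta)$ near $(-2/5,0)$, the rational function
$$f(\zeta)=\zeta+\alpha\zeta^2+\frac{\beta\zeta}{1-\zeta/2}$$
maps the unit disk conformally onto a starlike planar domain $D$, symmetric about the real axis. Let $\Omega\subset\R^4$ be obtained by rotating $D$ about this axis. Its boundary is algebraic. The Schwarz function of $\partial D$ is given by
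$${\mathcal S}(f(\zeta))=\frac1\zeta+\frac\alpha{\zeta^2}+\frac\beta{\zeta-1/2}.$$
So $T(z)={\mathcal S}(z)-z$ is holomorphic in $D$ except at $0$ and $a=f(1/2)$, and
$$T(z)=\frac c{z-a}+t_0+t_1(z-a)+\cdots,\qquad c=\beta f'(1/2).$$
The numbers $t_0,t_1$ are analytic in $(\alpha,\beta)$. For $\beta=0$ we have $t_0=3/2+15\alpha/4$, and at $(-2/5,0)$ we have $1+t_1={\mathcal S}'(a)=4$. By the implicit function theorem we can choose $\beta\neq0$ and $\alpha$ so that $t_0=0$ and $1+t_1\neq0$. Then
$${\rm Res}_a\,T^2=0,\qquad{\rm Res}_a\,(zT^2+T^3/3)=c^2(1+t_1)\neq0 .$$

Let $h$ be a real harmonic polynomial in $\R^4$, and let $\phi$ be a real polynomial with $\phi'(x_1)=h(x_1e)$. The average of $h$ over the rotations about the axis equals ${\rm Im}\,\phi(z)/x_2$ on $D$. Since $T=\overline z-z$ on $\partial D$, the symmetry of $D$ and Stokes' theorem give
$$\int_\Omega h\,dx=C\oint_{\partial D}T^2\phi\,dz,\qquad\int_\Omega x_1h\,dx=C\oint_{\partial D}\Big(zT^2+\frac{T^3}3\Big)\phi\,dz,$$
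with a constant $C\neq0$. Taking $h=0$ and $\phi=1$, we see that each of $T^2$ and $zT^2+T^3/3$ has opposite residues at $0$ and $a$.

The first integral therefore involves only derivatives of $\phi$, of positive order, at $0$ and $a$. So $\Omega$ is a quadrature domain with nodes $0$ and $ae$. The second integral is an expression of the same kind, plus a non-zero multiple of $\phi(a)-\phi(0)=\int_0^ah(ve)\,dv$. Thus $x_1\chi_\Omega$ has the exterior potential of a distribution $\mu'$ which consists of a part supported at the nodes and a non-zero uniform measure on the segment between them. The solution with data $x_1^3$ is
$$x_1^3-6(U^{\mu'}-U^{x_1\chi_\Omega}),$$
and it is unbounded near every point of the segment.\bigskip

\stm{Remark 5.3} The exceptional set in Theorem 4.5 a) contains the balls. For $n=4$ and suitable types it contains more, as the examples of [K] and Proposition 5.2 show. We have not decided whether $\R^3$ contains any smooth quadrature domain with algebraic boundary other than a ball.

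\end{document}
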